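# Capillary–gravity waves reach a trapped bubble, and Crapper's waves are unique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady periodic irrotational water waves with gravity and surface tension, on finite or infinite depth. For all positive values of the physical parameters, every continuum bifurcating from the flat state is compact and contains a path to a smooth wave whose surface touches itself and encloses a bubble of air. Stagnation, corners, contact with the bed and blow-up never occur. The proof uses a second new result: every pure capillary wave on deep water whose fluid speed is bounded above and away from zero is one of Crapper's explicit waves.

## 1. Introduction

### 1.1 Previous results

Branches of pure gravity waves lead to the Stokes corner. With surface tension, the computations of Schwartz and Vanden-Broeck [SV] and of Chen and Saffman [CS] indicate a different limit: the surface overturns, touches itself and traps a bubble.

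Global bifurcation theory for such waves has so far produced lists of alternatives.

- Walsh [W] allows vorticity and stratification. His continuum returns to a laminar flow, or approaches horizontal stagnation, or has unbounded velocity. He notes that surface tension seems to destroy the nodal arguments normally used to decide between such alternatives.
- Ambrose, Strauss and Wright [ASW] and Wahlén and Weber [WW] allow overhanging surfaces. Self-intersection is then one alternative among several. In [ASW] the others are unbounded length, curvature or velocity, and a return to the flat state.

Self-touching capillary or capillary–gravity waves were known in the explicit zero-gravity families [Cr, Ki], and for sufficiently small gravity by Córdoba, Enciso and Grubic [CEG], following Akers, Ambrose and Wright [AAW]. For a different problem, with constant vorticity and no surface tension, Cadiot and Haziot [CH] recently followed a branch to self-contact by a computer-assisted proof at one choice of parameters.

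Uniqueness of Crapper's waves [Cr] was also only partly known. Okamoto and Shōji [OS] excluded secondary bifurcation from them. Okamoto [O] proved uniqueness among periodic waves with a positivity property. Ifrim and Tataru [IT] excluded solitary waves.

### 1.2 Formulation

Take the density to be $1$ and the period to be $2\pi$. Let $g>0$ be gravity, $\sigma>0$ the surface tension and $c>0$ the wave speed. Put
$$\mu=\frac{c^2}{2\sigma},\qquad \gamma=\frac g\sigma .$$
The fluid is the image of $S=\{w=\alpha-it:0<t<d\}$ under a conformal map $z=x+iy$, and the complex potential is $cw$. The line $t=0$ maps to the free surface, and $t=d$ to the bed. Write
$$z'=e^F,\qquad F=\tau+i\theta .$$
The fluid speed in the moving frame is $ce^{-\tau}$, and the curvature of the surface is $e^{-\tau}\theta_\alpha$.

We fix $\gamma>0$ and a *depth law*. This means that either $d\equiv\infty$, or $d=d(\mu)$ is positive, real-analytic and nonincreasing, with $\mu d(\mu)\to\infty$ as $\mu\to\infty$. This covers deep water, fixed conformal depth as in [WW], and fixed mass flux $cd$ as in [W]. The mean over a period is denoted by $\langle\cdot\rangle$.

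A *solution* is a pair $(\mu,F)$ with the following properties. The function $F$ is $2\pi$-periodic, holomorphic in $S$ and smooth on $\overline S$. It satisfies $\langle e^F\rangle=1$, and $\theta=0$ on $t=d$ (if $d=\infty$, then $F\to0$ as $t\to\infty$). Finally, Bernoulli's law holds for some constant $b$:
$$\theta_\alpha=\mu e^{-\tau}-p\,e^{\tau},\qquad p=b-\gamma y,\qquad\text{on }t=0. \tag{1}$$

A *wave* is a solution for which $z$ is injective on $S$. It is *regular* if $z$ is injective on $\overline S$, and *touching* otherwise. A touching wave overhangs and encloses a bubble (§3.1). A solution is *flat* if $F=0$, and *symmetric* if $\theta$ is odd in $\alpha$.

We regard symmetric solutions as points $(\mu,\theta|_{t=0})$ of $(0,\infty)\times X$, where $X$ is the space of odd $2\pi$-periodic $C^{1,1/2}$ functions. Let $\mathcal W$ be the closure of the set of nonflat symmetric waves. Its flat points are the bifurcation points $P_n=(\mu_n,0)$, $n\ge1$ (see §6), where $\mu_n$ is the unique root of
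$$2\mu\coth(nd)=n+\gamma/n. \tag{2}$$

### 1.3 Results

**Theorem A.** *Fix any $\gamma>0$ and any depth law.*

*(a) There are positive constants $C,C_k,\mu_0$ such that every wave, symmetric or not, satisfies*
$$|\tau|\le C,\qquad |F^{(k)}|\le C_k(1+\mu)^k\quad(k\ge1)\qquad\text{on }\overline S,$$
*and every wave with $\mu<\mu_0$ is flat.*

*(b) Every connected component of $\mathcal W$ is compact.*

*(c) For every $n\ge1$ there is a continuous path in $\mathcal W$ from $P_n$ to a touching wave. All other waves on the path are regular.*

There is no smallness or nonresonance assumption, so the Wilton resonances $\mu_n=\mu_m$ are included. By (a), the fluid speed is everywhere comparable to $c$, and the surface stays at distance at least $e^{-C}d$ from the bed.

In the irrotational, constant-density case of [W, Theorem 1.1(a)], this decides between the alternatives. Horizontal stagnation is always approached, because the surface acquires a vertical tangent. The velocity never becomes unbounded.

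Now set $g=0$ and $d=\infty$, drop periodicity, and suppose $\tau$ is bounded. Then $b>0$ in (1), since otherwise $\tau_t$ would have a positive lower bound. Shifting $\tau$ and rescaling $w$ turns (1) into $\theta_\alpha=-\sinh\tau$.

**Theorem B.** *Let $F=\tau+i\theta$ be holomorphic in the lower half-plane and $C^1$ on its closure. Suppose that $\tau$ is bounded and that $\theta_\alpha=-\sinh\tau$ on $\mathbb R$. Then*
$$F=i\theta_0+2\log\frac{1+W}{1-W},\qquad W=ae^{-ikw},\qquad k=\frac{1+|a|^2}{1-|a|^2}, \tag{3}$$
*for some $\theta_0\in\mathbb R$ and $a\in\mathbb C$ with $|a|<1$.*

These are Crapper's waves, with $a=0$ the flat state. No periodicity, symmetry, decay, sign condition or injectivity is assumed.

**Scope.** We do not treat vorticity or stratification. A continuum may contain loops and several flat states in addition to its touching wave. The path in (c) may pass through secondary bifurcations, and we do not identify the minimal period of its endpoint.

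**Method.** Injectivity of $z$, through Koebe's distortion theorem, gives the bounds in (a). Theorem B then shows that fast waves look locally like Crapper waves. This yields a winding number that is constant along continua of fast waves and comparable to $\mu$, which proves (b). Part (c) follows by applying Rabinowitz's theorem at the highest mode in the continuum.

## 2. Proof of Theorem B

The function $\tau$ is bounded and harmonic, and $\tau_t=\theta_\alpha=-\sinh\tau$ on $\mathbb R$. Boundary Schauder estimates and interior gradient estimates give $|F'|\le C/(1+t)$.

**Step 1: two maps into the disc.** Choose real functions $\varphi_\pm$ on $\mathbb R$ with
$$\varphi_\pm'=\tfrac12(1+e^{\pm\tau}),\qquad \varphi_--\varphi_+=\theta .$$
This is possible by the boundary condition. The unimodular functions $B_\pm=e^{-i\varphi_\pm}$ satisfy
$$2iB_+'=B_++e^FB_-,\qquad 2iB_-'=B_-+e^{-F}B_+ . \tag{4}$$
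This linear system has holomorphic coefficients, so $B_\pm$ extend to holomorphic solutions in the half-plane. It also gives
$$B_+'=e^FB_-'. \tag{5}$$

The vector $Y=(e^{-F/2}B_+,\,e^{F/2}B_-)$ satisfies
$$\partial_t|Y|^2=-|Y_1+Y_2|^2-\tau_t\big(|Y_1|^2-|Y_2|^2\big)\le \frac{C}{1+t}|Y|^2 .$$
Hence $B_\pm$ grow at most polynomially in $t$, uniformly in $\alpha$. They are nonconstant, so the Phragmén–Lindelöf principle gives $|B_\pm|<1$ for $t>0$.

By (4), $B_\pm'$ and $B_\pm''$ are bounded. Therefore, uniformly in $\alpha$,
$$1-|B_\pm(\alpha-it)|^2=(1+e^{\pm\tau(\alpha)})\,t+O(t^2). \tag{6}$$
By (6) and the maximum principle, $\sup_{t\ge t_0}|B_\pm|<1$ for every $t_0>0$.

**Step 2: they induce the same hyperbolic metric.** We use the comparison argument behind Heins's theorem that critical points determine a finite Blaschke product up to an automorphism [H]. Put
$$\varrho_\pm=\frac{|B_\pm'|}{1-|B_\pm|^2},\qquad q=\tau+\log\frac{1-|B_-|^2}{1-|B_+|^2}.$$
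By (5), $\varrho_+=e^q\varrho_-$. By Step 1, $q$ is bounded. By (6), it tends to $0$ at the boundary, because $(1+e^{-\tau})/(1+e^\tau)=e^{-\tau}$. Moreover
$$\Delta q=4(\varrho_+^2-\varrho_-^2)=4\varrho_-^2(e^{2q}-1).$$
So $q^2$ is a bounded subharmonic function with zero boundary values, and $q\equiv0$.

Near a noncritical point, $B_-\circ B_+^{-1}$ is thus an orientation-preserving local isometry of the hyperbolic disc. Hence, by analytic continuation,
$$B_-=\frac{\xi B_++\chi}{\bar\chi B_++\bar\xi},\qquad |\xi|^2-|\chi|^2=1 .$$

**Step 3: integration.** Put $f=\bar\chi B_++\bar\xi$. By (5), $e^F=f^2$. By (4),
$$2if'=\bar\chi B_++f\,(\xi\bar\chi B_++|\chi|^2)=\xi f^2-\bar\xi .$$
Let $k=|\xi|$ and $f_0=\xi f/k$. Then $2if_0'=k(f_0^2-1)$. Also $|f_0-k|^2\le k^2-1$, with equality on $\mathbb R$. So $W=(f_0-1)/(f_0+1)$ satisfies $iW'=kW$, and $|W|^2=(k-1)/(k+1)$ on $\mathbb R$. This is (3). ∎

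## 3. Preliminaries

In §§3–5, $(\mu,F)$ is an arbitrary wave. Constants $C$ depend only on $\gamma$ and the depth law. Integrals without limits are taken over one period of the surface, with respect to $\alpha$ unless indicated otherwise. Put $\delta=\min(1,d)$. The depth law gives $\delta\ge 1/(C_0(1+\mu))$ for some constant $C_0$.

### 3.1 Geometry

Since $z$ is open and injective on $S$, the sets $z(\partial S)$ and $z(S)$ are disjoint.

If $d<\infty$, then $z(S)$ contains a horizontal collar just above the bed. The surface avoids this collar, and its $\alpha$-mean height above the bed is $d$. So the surface, and hence all the fluid, lies above the bed. By reflection, $z$ is univalent in the doubled strip $0<t<2d$.

For a touching wave it follows that $z(\alpha_1)=z(\alpha_2)$ for some $\alpha_1<\alpha_2$. Taking $\alpha_2-\alpha_1$ minimal gives a Jordan curve. The connected unbounded set $z(S)$ lies outside this curve, so its interior is a bubble of air. Also $x_\alpha<0$ somewhere on the curve, so the wave overhangs.

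### 3.2 Identities

Let $H$ be the oscillation of $y$ on the surface, and let $\ell=\int e^\tau$ be the length of one period. Green's formula and injectivity give
$$0\le\int (y-\min y)^j\,dx\le 2\pi H^j\qquad(j=1,2),$$
where the minimum is taken over the surface. Normalize $y$ by $\int y\,dx=0$. Then $\min y\le0\le\max y$ on the surface, and $|\int y^2dx|\le CH^2$.

On the surface put
$$u=\mu e^{-\tau},\qquad v=pe^\tau,\qquad h=e^{-i\theta}.$$
Then $\tau_t=\theta_\alpha=u-v$, and so $\int u=\int v$. At a highest point of the surface, $\cos\theta=1$ and $\theta_\alpha\le0$, so $p>0$ there. Since $p$ is smallest at that point, $p>0$ and $v>0$ on the whole surface.

Multiplying (1) by $h$ gives a complex form of Bernoulli's law (compare [Cw]):
$$ih_\alpha=\frac{\mu}{z'}-p\,\overline{z'} . \tag{7}$$
Integrating over a period gives
$$b=\mu J,\qquad J=\langle 1/z'\rangle\ge1 .$$
Here $J=1$ if $d=\infty$. Otherwise $J\geq 1$ follows from the Cauchy–Schwarz inequality on the bed.

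Next multiply (7) by the periodic function $z-w$, integrate, and take imaginary parts. Moving the contour to the bed, or to infinity, gives $\operatorname{Im}\langle (z-w)/z'\rangle=J\langle y\rangle$. Integrating the other terms by parts, we obtain
$$\ell=\int\cos\theta-2b\int y+\frac\gamma2\int y^2-\frac{3\gamma}2\int y^2dx\le C(1+bH+H^2). \tag{8}$$

### 3.3 Distortion

A univalent function $f$ on the unit disc satisfies $|(1-|\zeta|^2)f''/f'-2\bar\zeta|\le4$ [P, Chapter 1]. Transferred to the doubled strip, this reads
$$|sF_t+s'|\le2,\qquad s(t)=\frac{2d}\pi\sin\frac{\pi t}{2d}\qquad(s=t\text{ if }d=\infty). \tag{9}$$
Define
$$\eta(\alpha,t)=\frac{\mu t}{|z'(\alpha-it)|}.$$
For $t\le d$, (9) gives $|F'|\le3/s$ and $\partial_t\log\eta\ge 1/t-(2-s')/s\ge -C/d$. Hence
$$t|F'|\le5,\qquad \eta(\alpha,t)\le C\eta(\alpha,t')\qquad(0<t\le t'\le d). \tag{10}$$
For $t\le\delta$, the image of the disc of radius $t$ about $w$ is disjoint from its translate by $2\pi$. Koebe's one-quarter theorem gives
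$$t|z'|\le4\pi\qquad(0<t\le\delta). \tag{11}$$

**Lemma 1.** *Let $f$ be holomorphic for $|\alpha|<R$, $0<t\le1$, and continuous up to $t=0$, with $|f|\le At^{-k}$ for some $k\in\mathbb N$. Then $|\int_{\mathbb R}\phi f\,d\alpha|\le C(\phi,k)A$ for every $\phi\in C_c^\infty(-R,R)$.*

*Proof.* Let $I(t)=\int_{\mathbb R}\phi(\alpha)f(\alpha-it)\,d\alpha$. Then $I^{(j)}(t)=i^j\int_{\mathbb R}\phi^{(j)}f\,d\alpha=O(At^{-k})$ for each $j$. Expand $I(0)$ about $t=1$ by Taylor's formula. The remainder is a multiple of $\int_0^1t^kI^{(k+1)}\,dt=O(A)$. ∎

Let $r\le\delta$ and $\alpha_0\in\mathbb R$. By (10) and (11), Lemma 1 applies to $f(\alpha_0+rw)-f(\alpha_0-ir)$ for both $f=F$ and $f=z$. Thus
$$\Big|\int_{\mathbb R}\phi(\beta)\big(f(\alpha_0+r\beta)-f(\alpha_0-ir)\big)\,d\beta\Big|\le C(\phi),\qquad f\in\{F,z\}. \tag{12}$$
Take $f=F$ and let $\phi$ be the derivative of a cutoff function. Since $\theta_\alpha=u-v$ and $u,v>0$, we get
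$$\int_{|\alpha-\alpha_0|\le r}v\le\int_{|\alpha-\alpha_0|\le2r}u+C. \tag{13}$$

**Lemma 2.** *If $z$ is univalent in the lower half-plane, then a primitive $\zeta$ of $1/z'$ is unbounded.*

*Proof.* Suppose $\zeta$ is bounded. Then $A(t)=t/z'(-it)$ is bounded, by Cauchy's estimate. Put $Q=tA'/A=1-tF_t$, where $F=\log z'$. Inequality (9) says $|2-Q|\le2$, that is,
$$|Q|^2\le4\operatorname{Re}Q .$$
So $|A|$ increases to a limit $A_\infty\in(0,\infty)$, and $\int_1^\infty|Q|^2dt/t<\infty$. For fixed $R>1$, the Cauchy–Schwarz inequality then shows that $A(t)/A(T)\to1$ uniformly on $T\le t\le RT$ as $T\to\infty$. Hence
$$|\zeta(-iRT)-\zeta(-iT)|=\Big|\int_T^{RT}A\,\frac{dt}t\Big|\longrightarrow A_\infty\log R .$$
For large $R$ this contradicts the boundedness of $\zeta$. ∎

## 4. Proof of Theorem A(a)

### Step 1. A local estimate

*There is $\varepsilon_0>0$ such that, for $r\le\delta$, the inequality $\eta(\alpha_0,r)<\varepsilon_0$ implies $u(\alpha_0)<1/r$.*

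Suppose $ru(\alpha_0)\ge1$. Let $\alpha_1$ maximize $u(\alpha)(r-|\alpha-\alpha_0|)$ on $|\alpha-\alpha_0|\le r$, and put $R=1/(2u(\alpha_1))$. Then $2R\le r-|\alpha_1-\alpha_0|$, and $u\le1/R$ for $|\alpha-\alpha_1|\le R$.

In the box $|\alpha-\alpha_1|<R$, $0<t<R$, the maximum principle gives
$$\tau_t\le\frac1R+10\sum_\pm\frac{t}{(\alpha-\alpha_1\pm R)^2+t^2}.$$
Indeed, $\tau_t\le u\le1/R$ on the side $t=0$, and $\tau_t\le5/t$ on the other three sides.

Integrating along $\alpha=\alpha_1$ gives $\tau(\alpha_1-iR)\le\tau(\alpha_1)+11$, so $\eta(\alpha_1,R)\ge e^{-11}/2$. By (10), first $\eta(\alpha_1,r)$ and then $\eta(\alpha_0,r)$ are bounded below by positive constants. This proves the claim.

### Step 2. The height

We claim that
$$H\le C\log(2+\mu). \tag{14}$$
Fix $\alpha_0$ and put $\varepsilon_1=e^{-10}\varepsilon_0/2$. Let $r$ be the largest number in $(0,\delta]$ with $\eta(\alpha_0,r)\le\varepsilon_1$. It exists because $\eta\to0$ as $t\to0$.

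By (10) and Step 1, $u<1/r$ for $|\alpha-\alpha_0|\le2r$. By (13), $\int_Iv\le C$, where $I=[\alpha_0-r,\alpha_0+r]$. Since $p>0$ and $|(p^2)_\alpha|\le2\gamma v$, the oscillation of $p$ on $I$ is at most $C$. As $\gamma>0$, the same holds for $y$. By (12),
$$|y(\alpha_0)-y(\alpha_0-ir)|\le C .$$

For $r<t\le\delta$, the choice of $r$ and (11) give $|z'(\alpha_0-it)|\le\min(\mu t/\varepsilon_1,\,4\pi/t)$. Integrating in $t$,
$$|y(\alpha_0)-y(\alpha_0-i\delta)|\le C\log(2+\mu).$$
On the line $t=\delta$, the function $y$ is constant if $d\le1$, and is $4\pi$-Lipschitz otherwise. This proves (14).

We record two consequences. First, since $b\ge\mu$,
$$p/b\to1\quad\text{uniformly as }\mu\to\infty. \tag{15}$$
Second, suppose $\mu\le M$. On the line $t=\delta$, the mean of $z'$ is $1$, and the oscillation of $\tau$ is bounded by (10). So $\tau\ge-C_M$ on that line. This bounds $J$, and then (8) and $\int u=\int v$ give
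$$J+\max p+\ell+\int u\le C_M\qquad(\mu\le M). \tag{16}$$

### Step 3. The lower bound for $\tau$

Let $U=\max u$. The maximum principle gives $\tau_t\le U$ throughout $S$, since $\tau_t$ vanishes on the bed or at infinity. We claim that
$$U^2\le C(1+\mu\max p). \tag{17}$$

Otherwise there are waves with $U_j\to\infty$ and $\mu_j\max p_j/U_j^2\to0$. Since $\max p_j\ge\mu_j$, we have $U_j/(1+\mu_j)\to\infty$, and hence $U_j\delta_j\to\infty$.

Translate so that $u$ is largest at $\alpha=0$. This is also the point where $\tau$ is smallest in $\overline S$. Define rescaled maps by
$$\tilde z_j'(w)=e^{-\tau_j(0)}z_j'(w/U_j),\qquad \tilde z_j(-i)=0 .$$
Then $|\tilde z_j'|\ge1$ everywhere, and $|\tilde z_j'(-i)|\le e$. By (10) and Hurwitz's theorem, a subsequence converges to a univalent map $z_\infty$ of the half-plane.

Let $\zeta_j$ be the primitive of $1/\tilde z_j'$ that vanishes at $0$. These functions are $1$-Lipschitz, so they converge locally uniformly, up to the boundary, to a primitive $\zeta$ of $1/z_\infty'$. We show that $\zeta$ is bounded on $\mathbb R$. After passing to a subsequence there are two cases.

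*Case 1: $\mu_j$ is bounded.* The integral of $|\zeta_j'|$ over a rescaled period, which has length $2\pi U_j$, equals $\int u_j$. This is bounded by (16).

*Case 2: $\mu_j\to\infty$.* Equation (7) becomes
$$i\tilde h_j'=\zeta_j'-\epsilon_j\overline{\tilde z_j'},\qquad \epsilon_j=\mu_jp_j/U_j^2,\qquad |\tilde h_j|=1 .$$
Put $\epsilon_j^0=\mu_jb_j/U_j^2$, which tends to $0$. By (10) and Lemma 1, the boundary values $\tilde z_j'$ are bounded in the sense of distributions. So $\epsilon_j^0\overline{\tilde z_j'}\to0$ in distributions.

By (13), $\epsilon_j|\tilde z_j'|$ is bounded in $L^1_{\rm loc}$. By (15), $|\epsilon_j-\epsilon_j^0|=o(\epsilon_j)$ uniformly. Hence $(\epsilon_j-\epsilon_j^0)\overline{\tilde z_j'}\to0$ in $L^1_{\rm loc}$. It follows that $\zeta=ih_\infty+\text{const}$ on $\mathbb R$, where $h_\infty$ is a weak-$*$ limit of $\tilde h_j$ in $L^\infty$.

In both cases $\zeta$ is Lipschitz and bounded on $\mathbb R$. By the Phragmén–Lindelöf principle it is bounded in the half-plane. This contradicts Lemma 2 and proves (17).

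Now fix $M\ge1$ so that $b/2\le p\le2b$ whenever $\mu\ge M$. If $\mu\le M$, then $U\le C$ by (16) and (17), and so $\tau(\alpha)\ge\tau(\alpha-i\delta)-U\ge-C$. If $\mu\ge M$, then $U\le C\mu\sqrt J$, and
$$\pi\mu J\le\tfrac12b\ell\le\int v=\int u\le C\mu\sqrt J .$$
Hence $J\le C$ and $U\le C\mu$. For all waves, therefore,
$$\tau\ge-C,\qquad J\le C,\qquad p\le C(1+\mu). \tag{18}$$

### Step 4. The upper bound for $\tau$

We use the concentration argument of Brezis and Merle [BM]. Let $r=1/(C_0(1+\mu))\le\delta$, fix $\alpha_0$, and set $\tilde\tau(w)=\tau(\alpha_0+rw)$. On the boundary,
$$\tilde\tau_t=\tilde u-\tilde v,\qquad 0\le\tilde u=ru\le C,\qquad 0\le\tilde v=rp\,e^{\tilde\tau}\le Ce^{\tilde\tau}.$$
Moreover
$$\int_{-1}^1e^{\tilde\tau}\le C .$$
For $\mu\le M$ this follows from the length bound in (16). For $\mu\ge M$ it follows from (13), because $rp\ge1/C$.

By (12) and (18), $|\tilde\tau(-i)|\le C$. By (10), $\tilde\tau$ is then bounded in $L^1$ of the lower unit half-disc. Put
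$$V[f](w)=\frac1\pi\int_{-1}^1\log\frac2{|w-\beta|}\,f(\beta)\,d\beta .$$
The function $\tilde\tau-V[\tilde v-\tilde u]$ has zero normal derivative on $(-1,1)$. Its even extension is harmonic in the unit disc and bounded in $L^1$. Hence
$$|\tilde\tau-V[\tilde v]|\le C\quad\text{on }[-\tfrac12,\tfrac12]. \tag{19}$$

Suppose $\tilde\tau_j(0)\to\infty$ along some sequence of waves and base points. We may assume that $\tilde v_j\,d\beta$ converges weakly to a measure $\nu$ on $[-1,1]$. Then
$$\liminf_j V[\tilde v_j](\alpha)\ge\frac{\nu(\{0\})}\pi\log\frac2{|\alpha|}.$$
Fatou's lemma, (19) and the bound on $\int_{-1}^1 e^{\tilde\tau_j}$ force $\nu(\{0\})<\pi$.

So there are $\rho\in(0,\frac12)$ and $\nu_0<\pi$ with $\int_{-2\rho}^{2\rho}\tilde v_j\le\nu_0$ for large $j$. By Jensen's inequality, $e^{V[\tilde v_j]}$ is bounded in $L^q(-\rho,\rho)$ for $1<q<\pi/\nu_0$. By (19), so is $\tilde v_j$. Hölder's inequality now bounds $V[\tilde v_j](0)$, which contradicts (19).

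Thus $|\tau|\le C$. The rescaled Neumann data are now bounded, so $\tilde\tau$ is uniformly Hölder continuous. Using $p_\alpha=-\gamma e^\tau\sin\theta$, repeated Schauder estimates give $|F^{(k)}|\le C_kr^{-k}$ on the surface. The maximum principle extends these bounds to $\overline S$.

### Step 5. Slow waves are flat

We have $\langle\theta\rangle=0$ and $\int|\theta_\alpha|\le2\int u\le C\mu$. So $|\theta|\le\pi$ when $\mu$ is small. Divide (1) by $e^\tau$, differentiate, and test with $\theta$:
$$\int e^{-\tau}\theta_\alpha^2+\gamma\int e^\tau\theta\sin\theta=2\mu\int e^{-2\tau}\tau_\alpha\theta\le C\mu\int\theta_\alpha^2 .$$
We used $\|\tau_\alpha\|_2\le\coth(d)\|\theta_\alpha\|_2$, together with $d\ge d(1)$ for $\mu\le1$. For small $\mu$ this forces $\theta=0$. The proof of (a) is complete. ∎

## 5. Fast waves

**Proposition 3.** *There are constants $\mu_*$ and $C_*\geq 1$ such that every nonflat wave with $\mu\ge\mu_*$ satisfies, at every point of the surface,*
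$$F'\ne0\qquad\text{and}\qquad \mu\le-\partial_\alpha\arg F'\le C_*\mu .$$

*Proof.* Let $\mu$ be large, and put
$$G=F+\tfrac12\log J,\qquad m=\sup|G|>0,\qquad m_1=\min(1,m),\qquad\lambda=2\mu\sqrt J .$$
By (18), $2\mu\le\lambda\le C\mu$. Equation (1) becomes
$$\operatorname{Im}G'=-\lambda\sinh(\operatorname{Re}G)+\gamma ye^\tau . \tag{20}$$

*Decay with depth.* By (a), $H\le\int e^\tau|\sin\theta|\le Cm_1$. By (7), on the surface,
$$\mu\big(e^{-F}-Je^{\bar F}\big)=\partial_\alpha\Big(i(h-1)-\gamma\int_0^\alpha y\,d\bar z\Big).$$
The function in the large parentheses is periodic and bounded by $Cm_1$. The left side is harmonic in the doubled strip and takes the conjugate values on $t=2d$. It is therefore the $\alpha$-derivative of a harmonic function bounded by $Cm_1$.

The modulus of the left side is $\lambda|\sinh\operatorname{Re}G|$. Interior gradient estimates now give $|\operatorname{Re}G|\le Cm_1/(\mu t)$, and then $|G'|\le Cm_1/(\mu t^2)$, for $t\le d$. Integrating from $t=d$, where $\theta=0$, yields $|G|\le Cm_1/(\mu t)$.

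Taking $t=1/\mu$ and using $|G'|\le C\mu$ gives $m\le C$. Altogether,
$$|G|\le\frac{Cm}{1+\mu t}. \tag{21}$$
The derivative of $z-J^{-1/2}w$ is $O(|G|)$. Integrate it down to the line $t=\delta$, along that line, and back up. The horizontal part contributes nothing to the imaginary part if $d\le1$. This gives
$$H\le Cm\,\mu^{-1}\log\mu. \tag{22}$$

*A conserved quantity.* The imaginary part of (7) is
$$(\cos\theta+\gamma y^2/2)_\alpha=\lambda\operatorname{Im}\cosh G .$$
By the Cauchy–Riemann equations, the flow force
$$E=1-\cos\theta(\alpha)-\frac\gamma2y(\alpha)^2+\lambda\int_0^d\operatorname{Re}\big(\cosh G(\alpha-it)-1\big)\,dt \tag{23}$$
is therefore independent of $\alpha$.

*Local limits.* Take nonflat waves with $\mu_j\to\infty$ and $m_j\to m_\infty$, and take arbitrary points $\alpha_j$. Put $\tilde G_j(w)=G_j(\alpha_j+w/\lambda_j)$, and note that $\lambda_jd_j\to\infty$.

By (20)–(22) and Schauder estimates, $\tilde G_j/m_j$ is bounded in every $C^k$ up to the boundary. So a subsequence converges locally smoothly on the closed half-plane. Estimates (21) and (22) allow us to pass to the limit in $E_j/m_j^2$ by dominated convergence, and the gravity term disappears. There are two cases.

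1. Suppose $m_\infty>0$. By Theorem B and (21), $\tilde G_j$ converges to a function $G_\infty$ of the form (3) with $\theta_0=0$. Its flow force is again independent of $\alpha$. We evaluate it at a point where $W=|a|$, using $\cosh G_\infty-1=8W^2/(1-W^2)^2$. This gives
$$E_j\to\frac{4|a|^2}{1+|a|^2}.$$

2. Suppose $m_\infty=0$. The limit $G_\infty$ of $\tilde G_j/m_j$ satisfies $\operatorname{Re}(iG_\infty'-G_\infty)=0$ on $\mathbb R$. The function $iG_\infty'-G_\infty$ is bounded and decays with depth, so it vanishes. Thus $G_\infty=ae^{-iw}$, and
$$E_j/m_j^2\to|a|^2/4 .$$

First choose $\alpha_j$ with $|G_j(\alpha_j)|=m_j$. Then $a\ne0$, so along a subsequence $E_j/m_j^2$ has a positive limit. But $E_j$ does not depend on the base point. Along this subsequence, therefore, $a\ne0$ for every choice of the points $\alpha_j$.

When $a\ne0$, the derivative $G_\infty'$ has no zeros on $\mathbb R$. In case 2 we have $-\partial_\alpha\arg G_\infty'=1$. In case 1,
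$$-\partial_\alpha\arg G_\infty'=k\operatorname{Re}\frac{1+W^2}{1-W^2}\in[1,k^2].$$

If the proposition failed, there would be nonflat waves with $\mu_j\to\infty$ and points $\alpha_j$ at which either $F_j'=0$ or $-\partial_\alpha\arg F_j'\notin[\mu_j,j\mu_j]$. Since $2\mu_j\le\lambda_j\le C\mu_j$, this contradicts what we have just shown. ∎

## 6. Proof of Theorem A(b) and (c)

### 6.1 The fixed point equation

Given $\mu>0$ and $\theta=\sum\theta_n\sin n\alpha\in X$, put
$$\tau=\tau_0-\sum\theta_n\coth(nd)\cos n\alpha .$$
Then $\tau+i\theta$ extends to a holomorphic function $F$ that is real on the bed (at infinity, if $d=\infty$). Computing the mean there shows that $\langle e^F\rangle>0$. So there is a unique real $\tau_0$ with $\langle e^F\rangle=1$. Set
$$y=\int_0^\alpha e^\tau\sin\theta,\qquad b=\frac{\langle\mu e^{-\tau}+\gamma ye^\tau\rangle}{\langle e^\tau\rangle},\qquad K(\mu,\theta)=\int_0^\alpha\big(\mu e^{-\tau}-(b-\gamma y)e^\tau\big).$$
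The map $K:(0,\infty)\times X\to X$ is real-analytic. It gains a derivative, so it is completely continuous and its fixed points are smooth. These fixed points are exactly the symmetric solutions. Also $K(\mu,\cdot)$ preserves the subspace $X_N$ of $2\pi/N$-periodic functions.

The operator $I-K_\theta(\mu,0)$ multiplies $\sin n\alpha$ by
$$n^{-1}\big(n+\gamma/n-2\mu\coth(nd)\big).$$
This factor has negative $\mu$-derivative and vanishes only at $\mu_n$. By (2) and the monotonicity of $d$, we have $\mu_n\to\infty$.

Suppose that $\mu_{jN}\ne\mu_N$ for all $j\ge2$. Then, in $X_N$, exactly one simple eigenvalue crosses zero at $\mu_N$, and it does so transversally. Two classical theorems apply in $X_N$.

- **Crandall–Rabinowitz [CR].** Near $P_N$, the nonflat solutions form a single curve $\theta=s(\sin N\alpha+o(1))$, $s\neq0$.
- **Rabinowitz [R]; see [K, Theorem II.3.3].** In the closure of the nonflat solutions, the component of $P_N$ is either noncompact or contains a different flat point.

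Let $\mathcal Z$ be the closure of the set of nonflat symmetric solutions, injective or not. By the implicit function theorem, its flat points are among the $P_n$. Every $P_n$ occurs: apply the Crandall–Rabinowitz theorem with the largest $N$ for which $\mu_N=\mu_n$.

The set $\mathcal O$ of pairs $(\mu,\theta)$ for which $z$ is injective on $\overline S$ is open. Indeed, $e^{-iz}$ as a function of $e^{-iw}$ is an immersion of a closed annulus or disc, and embeddings form a $C^1$-open set. By Hurwitz's theorem, a limit of waves is a wave. So $\mathcal W$ is the set of waves in $\mathcal Z$, and it contains $\mathcal Z\cap\mathcal O$.

Finally, $\mathcal Z$ is locally path-connected. By analytic Lyapunov–Schmidt reduction, the solution set is locally an analytic subset of a finite-dimensional analytic manifold. The flat solutions are cut out by the analytic equation $\int\theta^2=0$. So $\mathcal Z$ is locally the closure of a semianalytic set. Such a closure is semianalytic, and semianalytic sets can be triangulated [Ł].

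### 6.2 Proof of (b)

The function $(n+\gamma/n)\tanh(nd)$ is strictly increasing in $n$ for $n\ge\sqrt\gamma$. After enlarging $\mu_*$, each $\mu_n\ge\mu_*$ therefore corresponds to a single $n$.

For a nonflat wave with $\mu\ge\mu_*$, let $\mathcal N$ be the clockwise winding number of $F'$ over one period of the surface. By Proposition 3, it is well defined and locally constant, and
$$\mu\le\mathcal N\le C_*\mu .$$
By the Crandall–Rabinowitz theorem in $X$, we have $\mathcal N=n$ on the nonflat waves near $P_n$. So $\mathcal N$ extends to a locally constant function on $\mathcal W\cap\{\mu\ge\mu_*\}$, with the same bounds. Here we take $\mu_*$ different from every $\mu_n$.

For each integer $N>C_*\mu_*$, the set $\{\mu\ge\mu_*,\ \mathcal N=N\}$ is closed in $\mathcal W$. It is also open, because $\mu>\mu_*$ on it. A component of $\mathcal W$ either lies in one of these sets, and then $\mu\le N$ on it, or avoids all of them, and then $\mu\le C_*\mu_*$ on it.

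So $\mu$ is bounded above on each component. By (a), it is also bounded below, and $\theta$ is bounded in every $C^k$. Components are closed, so they are compact by the Arzelà–Ascoli theorem. ∎

### 6.3 Proof of (c)

Let $\mathcal R$ be the component of $\mathcal Z\cap\mathcal O$ that contains $P_n$. It is path-connected and open in $\mathcal Z$. Its closure is a connected subset of $\mathcal W$, and is compact by (b).

Suppose that $\mathcal R$ is closed. Then it is a compact component of $\mathcal Z$. Let $N$ be the largest integer with $P_N\in\mathcal R$; it exists because $\mu_k\to\infty$. We restrict to $X_N$, a standard use of symmetry in this problem (compare [JT]).

By maximality, $\mu_{jN}\ne\mu_N$ for all $j\ge2$, so Rabinowitz's theorem applies in $X_N$. The resulting continuum is a closed subset of $\mathcal R$, so it is compact. It must therefore contain another flat point. The only possibilities in $X_N$ are the points $P_{jN}$ with $j\ge2$, and these contradict the choice of $N$.

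So there is a point in $\overline{\mathcal R}\setminus\mathcal R$, and it lies outside $\mathcal O$. Since $\mathcal Z$ is locally path-connected, a path in $\mathcal Z$ joins $P_n$ to this point. Stop the path when it first leaves $\mathcal O$. The endpoint is a limit of regular waves, so it is a wave. It is not regular, so it is touching. ∎

**Remark.** Suppose the $\mu_k$ are pairwise distinct. Then $\mathcal Z$ is a single curve near each $P_k$, and its two halves are translates of each other by $\pi/k$. If waves are identified up to horizontal translation, the path can be shortcut near each of the finitely many flat states it meets. It can therefore be chosen to leave $P_n$ along the local branch and never return to a flat state.
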